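\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{setup}[thm]{Setup}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Exp}{\mathbb E}
\newcommand{\sm}{\setminus}
\newcommand{\val}{\operatorname{val}}
\newcommand{\dist}[1]{\|#1\|_{\mathbb T}}

\title{Resolutions and edge-colourings of Steiner systems with block size four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be a Steiner system $S(2,4,n)$. We show that the blocks of $H$ can be partitioned into $n/3+O(\log n)$ matchings; the best previous error term was a power of $n$. For large $n$ we also show that the trivial lower bound on the number of matchings is attained unless $H$ is close to a divisibility barrier. It follows that almost every $S(2,4,n)$ with $n\equiv4\pmod{12}$ is resolvable. Hou and Zhang recently proved the corresponding statement for $S(t,k,n)$ with $k<2t$, and ours is the smallest case outside that range.
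\end{abstract}
\maketitle

\section{Introduction}

The problem of splitting a design into as few matchings as possible goes back to Kirkman's schoolgirl problem. A \emph{Steiner system} $S(t,k,n)$ is a family $H$ of $k$-subsets (\emph{blocks}) of a set of $n$ \emph{points}, such that any $t$ points lie in exactly one block. Its \emph{chromatic index} $\chi'(H)$ is the least number of matchings into which it can be partitioned, and $H$ is \emph{resolvable} if it can be partitioned into perfect matchings. In this paper we determine the chromatic index of every $S(2,4,n)$ up to a logarithmic error, and that of almost every $S(2,4,n)$ exactly.

\subsection{The chromatic index}
An $S(2,4,n)$ exists if and only if $n\equiv1,4\pmod{12}$ \cite{Ha}. It has $n(n-1)/12$ blocks, and each point lies in $D=(n-1)/3$ of them. A matching has at most $\lfloor n/4\rfloor$ blocks, so
\[
\chi'(H)\ge m:=\begin{cases}D&\text{if }n\equiv4\pmod{12},\\ D+1&\text{if }n\equiv1\pmod{12}.\end{cases}
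\]
In the first case equality means that $H$ is resolvable, and such systems exist for all these $n$ \cite{HRW}.

The known upper bounds come from the nibble method. Pippenger and Spencer \cite{PS} proved that $\chi'(H)=n/3+o(n)$, and Molloy and Reed \cite{MR} reduced the error to $O(n^{3/4}\log^4n)$. Kang, K\"uhn, Methuku and Osthus \cite{KKMO} reduced it further to $n^{3/4-\delta}$ for any $\delta<1/148$. Even for a single matching, their bound on the number of uncovered points, which improves on \cite{AKS}, is $n^{2/3-\delta}$ for any $\delta<1/96$. Our first result replaces these powers by a logarithm.

\begin{thm}\label{main}
Every $S(2,4,n)$ has chromatic index at most $n/3+O(\log n)$.
\end{thm}

\subsection{Random Steiner systems}
Kwan \cite{Kw} proved that almost every Steiner triple system of order $3$ modulo $6$ has a perfect matching, and Ferber and Kwan \cite{FK} conjectured that almost every such system is resolvable. Bowtell and Montgomery \cite{BM} proved the analogue for Latin squares. Very recently, Hou and Zhang \cite{HZ} proved that almost every $S(t,k,n)$ with $k\mid n$ is resolvable whenever $2\le t<k<2t$; see also \cite{RSTS} for triple systems.

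Their proof uses many switches of bounded size, each a pair of matchings whose point sets differ by exchanging one point. One does not expect these to be available when $k=2t$. Indeed, for $S(2,4,n)$ a first moment heuristic predicts only $O(1/n)$ switches of each bounded size for a given pair of points. We show that the conclusion holds nonetheless.

\begin{thm}\label{random}
There is $c>0$ such that, for large $n\equiv1,4\pmod{12}$, all but an $e^{-cn^2}$ proportion of the systems $S(2,4,n)$ on $n$ labelled points have chromatic index $m$. In particular, almost every $S(2,4,n)$ with $n\equiv4\pmod{12}$ is resolvable.
\end{thm}

\subsection{Divisibility barriers}
Let $V$ be the point set of $H$. Given $\theta:V\to\R/\Z$ and $S\subseteq V$, write $\theta(S)=\sum_{x\in S}\theta(x)$. If $\theta$ vanishes on every block but not on $V$, then $H$ has no perfect matching. For dense hypergraphs, such obstructions were described through the lattice generated by the robustly available edges by Keevash and Mycroft \cite{KM} and by Keevash, Knox and Mycroft \cite{KKM}. We need an approximate version. Write $\dist{\cdot}$ for the distance to zero in $\R/\Z$.

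\begin{defin}
A \emph{barrier} for $H$ is a map $\theta:V\to\R/\Z$ such that
\begin{enumerate}[(B1)]
\item $\dist{\theta(e)}\le(\log n)^{-2}$ for all but at most $n^2(\log n)^{-2}$ blocks $e$, and
\item no arc of length $1/100$ contains $\theta(x)$ for more than $0.9n$ points $x$.
\end{enumerate}
\end{defin}

Theorem~\ref{random} follows from our main structural result, which involves no randomness.

\begin{thm}\label{structure}
If $n$ is sufficiently large and $H$ is an $S(2,4,n)$ with no barrier, then $\chi'(H)=m$.
\end{thm}

\subsection{Contents}
We deduce Theorem~\ref{random} from Theorem~\ref{structure} in Section~\ref{sec:random}, and outline the remaining proofs in Section~\ref{sec:outline}. Section~\ref{sec:prelim} contains preliminaries. We find absorbers in Section~\ref{sec:abs}, and study the lattice generated by the blocks that have many absorbers in Section~\ref{sec:lattice}. The key lemmas are in Section~\ref{sec:key}, and Section~\ref{sec:proof} completes the proofs of Theorems~\ref{main} and~\ref{structure}.

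\subsection{Notation and terminology}
We identify points with unit vectors of $\Z^V$, and sets or tuples of points with the corresponding sums. For $z\in\Z^V$ we write $|z|$ for the $\ell_1$-norm. The \emph{colours} are the elements of $[m]$. A \emph{slot} is a pair $(x,c)\in V\times[m]$, and a block $e$ of colour $c$ \emph{covers} the slots $(x,c)$ with $x\in e$. Thus a colouring is proper if and only if it covers no slot twice. All implied constants are absolute.

\section{Random Steiner systems}\label{sec:random}

Keevash \cite[Section 6]{Ke} showed that for $n\equiv1,4\pmod{12}$ the number of systems $S(2,4,n)$ is
\begin{equation}\label{count}
\big((1+o(1))e^{-5}n^2/2\big)^{n(n-1)/12}.
\end{equation}
We bound the number with a barrier by the entropy method, as used by Linial and Luria \cite{LL}.

\begin{proof}[Proof of Theorem~\ref{random}]
Round the values of a barrier $\theta$ to the nearest multiple of $1/1000$. There are at most $1000^n$ outcomes; fix one. Let $\mathcal F$ be the family of $4$-sets whose rounded sum is within $3/1000$ of zero. By (B1), all but $n^2(\log n)^{-2}$ blocks are in $\mathcal F$. By (B2), any three points lie in at most $0.9n$ members of $\mathcal F$, so any pair lies in at most $\Delta=0.45n^2$.

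The set $X$ of blocks outside $\mathcal F$ can be chosen in $e^{o(n^2)}$ ways. Fix it, and let $H$ be uniformly random among the systems with $H\sm\mathcal F=X$. Give the pairs of points independent uniform times in $[0,1]$, and reveal the blocks containing them in order of decreasing time. Let $N_P$ be the number of possibilities for the block containing $P$ when $P$ is reached. The entropy of $H$ is at most $\sum_P\Exp\log N_P$.

Fix $H$, a pair $P$ and its time $t$. Then $N_P=1$ unless $P$ is the first of the six pairs of its block, which has probability $t^5$. Condition on this event. All but $O(n)$ of the $4$-sets containing $P$ have their six pairs in six different blocks. Such a set remains possible only if $30$ further pairs come after $P$, which has probability $t^{30}$. By Jensen's inequality,
\[
\Exp\log N_P\le\int_0^1t^5\log\big(\Delta t^{30}+O(n)\big)\,dt=\tfrac16\big(\log\Delta-5+o(1)\big).
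\]
Comparing with \eqref{count}, the proportion of systems with a barrier is at most $(0.9+o(1))^{n(n-1)/12}$. Now apply Theorem~\ref{structure}.
\end{proof}

\section{Outline of the proofs}\label{sec:outline}

We colour most blocks by the nibble, and then use reserved blocks and slots to give every block a colour. This disturbs the colours of certain special blocks, called root blocks. The main task is to prepare a structure that can compensate for any such disturbance.

Our basic device is a walk on tuples of $O(\log n)$ points, which moves by exchanging two points of a block for the other two. It resembles the chains used for $3$-query locally correctable codes by Kothari and Manohar \cite{KoM} and by Alrabiah and Guruswami \cite{AG}. The walk has two consequences. First, almost every block is \emph{good}, in that typical configurations built around it have many absorbers of polylogarithmic size. Second, modulo a few good blocks, any short vector in $\Z^V$ is equivalent to one of norm $O(\log n)$.

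The first fact allows us to simulate inside $H$ any sparse \emph{network} made of copies of good blocks, even one that uses the same block many times. The second allows us to design a network that adds up all the disturbances while storing only short vectors. For a single matching in a Latin square, a similar role is played by the addition structure of Montgomery \cite{Mo23}. Our network routes its totals onto the edges of a binary tree on the colours, leaving one short vector on each edge. If $H$ has no barrier then these vectors can be cancelled. In general we cancel each of them by uncolouring $O(\log n)$ blocks, and then colour those blocks greedily.

Swapping two matchings between two colours is a technique also used in \cite{BM,HZ}. Our use of the nibble, through an exact fractional colouring, is similar to that in \cite{HZ}.

\section{Preliminaries}\label{sec:prelim}

\begin{setup}
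From now on $n$ is sufficiently large, $H$ is an $S(2,4,n)$ on $V$, and
\[
\gamma=10^{-6},\qquad p=n^{-\gamma},\qquad \sigma=n^{-\gamma/10},\qquad r=\lceil10\log_2n\rceil+1,\qquad s=5r.
\]
\end{setup}

\subsection{Matchings}
We use the following theorem of Ehard, Glock and Joos, specialised to our parameters.

\begin{thm}[\cite{EGJ}]\label{EGJ}
Let $\varepsilon=1/2500$ and let $\Delta$ be sufficiently large. Let $\mathcal G$ be a $5$-uniform hypergraph with maximum degree at most $\Delta$, codegrees at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\varepsilon^2})$ edges. Given at most $\exp(\Delta^{\varepsilon^2})$ sets $S$ of edges, each of size at least $\Delta^{3/2}$, there is a matching in $\mathcal G$ containing $(1\pm\Delta^{-\varepsilon})|S|/\Delta$ edges of each $S$.
\end{thm}

We also use Montgomery's template \cite{Mo19}; see \cite[Lemma 2.1]{Mo23}.

\begin{lemma}\label{template}
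For large $h$ there is a bipartite graph of maximum degree at most $100$, with classes $X$ and $Y\cup Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, which has a perfect matching between $X$ and $Y\cup Z'$ for every $Z'\subseteq Z$ of size $h$.
\end{lemma}

\subsection{Passes}
Define a distribution $\mu$ on $V^4$ as follows. Choose the first two entries independently and uniformly. If they differ, complete them to a block, in random order; otherwise make all four entries equal. Then $\mu$ is invariant under permuting the entries, and any two entries are independent and uniform. We call a sample from $\mu$ a \emph{tuple}.

A \emph{register} is an element $A$ of $\Omega_0=(V^2)^r$. Its coordinates $(a_i,b_i)$ are its \emph{cells}, and we put $\val(A)=\sum_i(a_i-b_i)$.

\begin{defin}
A \emph{pass} starts from a point $x$, a register $A$ and a non-empty set $I\subseteq[r]$. It maintains a point called the \emph{carrier}, initially $x$, and visits the cells in $I$ in increasing order. When the carrier $u$ visits the cell $(a,b)$, we draw a tuple $(u,a,v,a')$ and then a tuple $(v,b,u',b')$, each from $\mu$ conditioned on its first two entries. The cell becomes $(b',a')$ and the carrier becomes $u'$. We give the first tuple the sign $+$ and the second the sign $-$.
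\end{defin}

Let $y$ be the final carrier and $A'$ the final register. The signed sum of the tuples is
\begin{equation}\label{pass}
x-y+\val(A)-\val(A').
\end{equation}
The \emph{positions} of a pass are the entries of its unvisited cells and of its tuples, where the entry shared by two consecutive tuples is counted once. A position is \emph{fresh} if it is not an entry of $A$. Let $\Pi$ be the law of a pass when $x$, $A$ and $I$ are independent and uniform. Let $\Pi_{x,y}$ be $\Pi$ conditioned on the two ends $x$ and $y$.

\begin{lemma}\label{passes}\leavevmode
\begin{enumerate}[(i)]
\item Under $\Pi$, given $I$, any two positions are independent and uniform. Read backwards, $\Pi$ is the corresponding law for passes that visit their cells in decreasing order.
\item Under $\Pi$, given $A$ and $I$, every fresh position is uniform, and every tuple has law $\mu$ conditioned on one entry.
\item Under $\Pi_{x,y}$, given $I$, every position other than the ends is uniform. Every tuple has law $\mu$, or $\mu$ conditioned on one entry being $x$ or $y$.
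\item Under $\Pi_{x,y}$, the density $g_{x,y}(A)=n\Pi(y\mid x,A)$ of $A$ with respect to the uniform measure has variance at most $n^{-9}$. The same holds for $A'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $I$. Under $\Pi$, each cell entry is uniform and independent of the past at the moment when it is used. So the tuples $e_1,\dots,e_j$, where $j\ge2$, form a Markov chain in which each is drawn from $\mu$ conditioned on the entry shared with its predecessor. The unvisited cells are independent of this chain. This description is symmetric under reversal. Each entry of $e_i$ other than the first is uniform and independent of $e_1,\dots,e_{i-1}$, which gives (i). In particular, $y$ is independent of $(e_1,\dots,e_{j-1})$, and by symmetry $x$ is independent of $(e_2,\dots,e_j)$. This gives (iii).

Now condition on $A$. If the first entry of a tuple is uniform, then the tuple has law $\mu$ conditioned on its second entry, so its last two entries are uniform. This gives (ii) by induction.

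For (iv) we argue as for random subproducts in groups \cite{ER}. The function $g_{x,y}$ is the average over $I$ of $g_I(A)=n\Pi(y\mid x,A,I)$, which lies in $[0,n]$. Suppose that $i\in I$, and average $g_I$ over cell $i$ alone. The carrier leaving this cell is uniform, and it stays uniform through the later cells, so the average is $1$. If $i\notin J$ then $g_J$ does not depend on cell $i$. Hence the $g_I$ have mean $1$ and are uncorrelated, and $g_{x,y}$ has variance at most $n/(2^r-1)\le n^{-9}$. The statement for $A'$ follows by reversal.
\end{proof}

\subsection{Closed walks}
The next lemma is a weighted form of an argument of Janzer \cite{Ja}; see also \cite{JS}.

\begin{lemma}\label{walks}
Let $G$ be a directed multigraph with at least one and at most $2^\ell$ nodes, each with an outgoing arc. Suppose that the arcs have positive weights and come in opposite pairs of equal weight. Suppose also that some arcs \emph{clash} with others, and that for any arc $f$ and any node, the arcs leaving this node that clash with $f$ carry at most a $\delta$ proportion of its outgoing weight. If $32\delta\ell^3<1$, then there is a closed walk of length $2\ell$ in which no arc clashes with any of the $\ell$ arcs cyclically before it, and whose reverse has the same property.
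\end{lemma}

\begin{proof}
Let $P$ be the transition matrix of the random walk on $G$. It is reversible with respect to the outgoing weights $d(\cdot)$. Weight each walk by the product of the transition probabilities of its arcs. The closed walks of length $2j$ then have total weight $t_j=\operatorname{tr}P^{2j}\ge1$, and their weights are invariant under rotation and reversal. H\"older's inequality applied to the eigenvalues gives $t_{\ell-1}\le2t_\ell$.

Consider a walk $Q$ of length $\ell$ from $a$ to $b$, followed by an arc $e$ from $b$ to $c$ that clashes with some arc of $Q$. Let $\sum^*$ denote the sum over all such $(Q,e)$. The closed walks that begin in this way have total weight $w=\sum^*P(Q)P(e)P^{\ell-1}(c,a)$. By Cauchy--Schwarz,
\[
w^2\le\Big(\sum\nolimits^*P(Q)P(e)P^\ell(b,a)\Big)\Big(\sum\nolimits^*P(Q)P(e)\frac{P^{\ell-1}(c,a)^2}{P^\ell(b,a)}\Big).
\]
The first factor is at most $\delta\ell t_\ell$. By reversibility, the second is at most
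\[
\sum_{a,b,c}\frac{d(b)}{d(a)}P(b,c)P^{\ell-1}(c,a)^2=\sum_{a,c}\frac{d(c)}{d(a)}P^{\ell-1}(c,a)^2=t_{\ell-1}.
\]
So $w\le\sqrt{2\delta\ell}\,t_\ell$. There are $4\ell$ choices of a starting place and a direction, and $4\ell w<t_\ell$.
\end{proof}

\section{Absorbers}\label{sec:abs}

An \emph{obstacle} consists of a set $U$ of at most $\sigma n$ points and a set $\mathcal U$ of blocks with maximum degree at most $\sigma n$. We say that $T\subseteq V$ is \emph{absorbable} if the following holds for every obstacle with $U\cap T=\emptyset$. There are matchings $M^+$ and $M^-$ in $H\sm\mathcal U$, with no common block and at most $r^5$ blocks each, such that $V(M^-)$ is disjoint from $U\cup T$ and $V(M^+)=V(M^-)\cup T$.

A \emph{random flower} is built in three rounds. Draw a tuple, the \emph{centre}. Through each of its four entries draw a tuple, called a \emph{petal}. Through each of the twelve new entries draw an \emph{outer} tuple. Here `through $x$' means from $\mu$ conditioned on the first entry being $x$. The $36$ new entries of the outer tuples form the \emph{crown}. The $52$ positions of a flower are pairwise independent and uniform. We call the flower \emph{sound} if these positions are distinct points and the crown is absorbable.

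\begin{lemma}\label{flowers}
A random flower is sound with probability at least $1-2\sqrt\sigma$.
\end{lemma}

\begin{proof}
Suppose not. Then with probability at least $\sqrt\sigma$ the positions are distinct but the crown is not absorbable. For each non-absorbable set, fix an obstacle that witnesses this.

We define a random \emph{move}. Draw a flower, with crown $x_1,\dots,x_{36}$, and nine independent \emph{extra} tuples, with entries $y_1,\dots,y_{36}$. Then draw independent passes with laws $\Pi_{x_j,y_j}$. Each of these has marginal law $\Pi$. The move goes from the sequence $\mathbf A\in\Omega:=\Omega_0^{36}$ of initial registers to the sequence $\mathbf A'$ of final registers. It has fewer than $r^2$ positions and tuples.

Give the petals and the extra tuples the sign $+$, and the centre and the outer tuples the sign $-$. Every position other than a register entry then lies in two tuples of opposite signs. By \eqref{pass}, the signed sum of all the tuples is $\sum_j(\val(A_j)-\val(A'_j))$.

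Call a move \emph{admissible} if
\begin{itemize}
\item all its positions are distinct points, and its crown is not absorbable;
\item its positions and tuples outside the flower avoid the obstacle of its crown;
\item for each of its initial and final registers, the densities in Lemma~\ref{passes}(iv) are at most $2$ for all $x,y$.
\end{itemize}
By Lemma~\ref{passes}(i) and (iii), two positions coincide with probability $O(r^4/n)$. A tuple conditioned on at most one entry lies in $\mathcal U$ with probability at most $4\sigma$. So by (iii), given the flower, the second condition fails with probability $O(r^2\sigma)$. By (iv) and Chebyshev's inequality, the third fails with probability $O(n^{-7})$. Hence a move is admissible with probability at least $\sqrt\sigma/2$.

Form a directed multigraph on $\Omega$ with an arc and a reverse arc for each admissible move, both weighted by its probability. On a reverse arc we negate the signs. The \emph{fresh} positions of an arc are those that are not entries of the node it leaves. Repeatedly delete nodes of outgoing weight less than $\sqrt\sigma/(4|\Omega|)$. This destroys moves of total probability less than $\sqrt\sigma/4$, so a non-empty graph $G$ remains.

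Say that $e$ clashes with $f$ if a fresh point of $e$ is a point of $f$, or if a fresh point or a block of $e$ belongs to the obstacle of $f$. Consider a node $\mathbf A$ at which some admissible move starts. By the density bound, for any event $\mathcal E$,
\[
\mathbb P(\mathcal E\text{ and the move starts at }\mathbf A)\le\frac{2^{36}}{|\Omega|}\cdot
\begin{cases}\mathbb P(\mathcal E)&\text{if $\mathcal E$ depends on the flower and extra tuples},\\
\Pi(\mathcal E\mid A_j)&\text{if $\mathcal E$ depends on the $j$th pass.}\end{cases}
\]
By Lemma~\ref{passes}(ii), the forward arcs leaving $\mathbf A$ that clash with a given $f$ therefore have total weight $O(r^2\sigma/|\Omega|)$. By reversal, the same holds for the reverse arcs. So Lemma~\ref{walks} applies to $G$, with $\delta=O(r^2\sqrt\sigma)$ and $\ell=8r^2$. Let $e_1,\dots,e_{2\ell}$ be the resulting closed walk, oriented so that $e_1$ is a forward arc.

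Of any two of these arcs, one is among the $\ell$ arcs before the other. So all fresh points on the walk are distinct. A non-fresh point in a block of $e_i$ was created as a fresh point by the previous arc that changed its cell, and it has the opposite sign there. Thus each point lies either in no block of the walk, or in exactly one positive and one negative block. The positive blocks and the negative blocks therefore form two matchings with the same point set.

Remove the flower of $e_1$, and let $T$ be its crown. This removes $52$ points from the negative matching, but only the $16$ points outside $T$ from the positive one. After also removing any common blocks, we have matchings $M^+,M^-$ of size at most $r^5$, where $V(M^+)$ is the disjoint union of $V(M^-)$ and $T$.

Finally, these matchings avoid the obstacle of $T$. For $e_1$ this follows from admissibility. For $e_2,\dots,e_{\ell+1}$ it follows from the absence of clashes, since their non-fresh points are inherited from earlier arcs. For the other arcs we argue in the same way along the reverse walk. This contradicts the choice of the obstacle.
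\end{proof}

Put $\eta=(2\sqrt\sigma)^{1/4}$. Call a block \emph{good} if a random flower with this centre is unsound with probability at most $\eta^2$. Let $V_0$ be the set of points $x$ such that a tuple through $x$ is a good block with probability at least $1-\eta$. Let $H_0$ be the set of good blocks contained in $V_0$. Two applications of Markov's inequality give $|V\sm V_0|\le\eta n$. It follows that
\begin{equation}\label{good}
\text{a tuple, even if conditioned on one entry in $V_0$, is in $H_0$ with probability at least $1-5\eta$.}
\end{equation}

\section{The lattice of good blocks}\label{sec:lattice}

The \emph{cost} $\|z\|$ of $z\in\Z^{V_0}$ is the minimum of $\sum|a_e|$ over all expressions $z=\sum_{e\in H_0}a_ee$ with integer coefficients. It is infinite if there is no such expression.

\begin{lemma}\label{compress}
For any $z\in\Z^{V_0}$ with $|z|\le r^3$ there is $z'\in\Z^{V_0}$ with $|z'|\le s$ and $\|z-z'\|\le r^5$.
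\end{lemma}

\begin{proof}
Fix $e\in H_0$ and $o\in V_0$. Choose integers $i,j$ with $|i|\le3$ and $|j|\le|z|/4$ so that $z-je-io$ has coordinate sum zero. Write this vector as $\sum_{t\le q}(x_t-y_t)$, with $x_t,y_t\in V_0$ and $q\le2r^3$.

By Lemma~\ref{passes}(iv), both registers of a pass with law $\Pi_{x_t,y_t}$ are within $n^{-4}$ of uniform in total variation. So we can couple these $q$ passes so that, with probability $1-o(1)$, each starts from the register at which the previous one ends. By Lemma~\ref{passes}(iii) and \eqref{good}, all their tuples are in $H_0$ with probability $1-o(1)$. Fix such an outcome, with first register $A$ and last register $A'$. By \eqref{pass}, we may take $z'=io+\val(A')-\val(A)$.
\end{proof}

Next we show that all computations with short vectors can be carried out using one small set of blocks. Put $Q=r^{22}$.

\begin{lemma}\label{basis}
There are $B\subseteq V_0$ with $|B|\le r^2$, a linear map $\rho:\Z^{V_0}\to\Z^B$, and $E\subseteq H_0$ with $|E|\le Q$, such that
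\begin{enumerate}[(i)]
\item $\rho(x)\in\{0,\pm1\}^B$ and $\|x-\rho(x)\|\le2r^5$ for every $x\in V_0$;
\item if $|z|\le r^2$ and $\|z\|\le r^{18}$, then $\rho(z)$ is an integer combination of $E$ with coefficients in $[-Q,Q]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $B\subseteq V_0$ be maximal such that no non-zero vector in $\{0,\pm1\}^B$ has cost at most $2r^5$. There are at most $(2n+1)^s\le2^{r^2}$ vectors of norm at most $s$. So if $B$ contained $r^2+1$ points, then Lemma~\ref{compress} would give the same $z'$ for two different subsets of them, a contradiction. Maximality provides $\rho(x)$ for $x\notin B$, and we put $\rho(x)=x$ for $x\in B$.

Let $\mathcal Y=\{y\in\Z^B:\|y\|\le r^{19}\}$, and let $\mathcal Y_0\subseteq\mathcal Y$ be a maximal set whose subset sums are distinct. Any $r^3$ members of $\mathcal Y$ have at most $(9r^{22})^{r^2}<2^{r^3}$ different subset sums, so $|\mathcal Y_0|<r^3$. By maximality, every member of $\mathcal Y$ is a $\{0,\pm1\}$-combination of $\mathcal Y_0$. Let $E$ consist of the blocks in one cheapest expression for each member of $\mathcal Y_0$. If $z$ is as in (ii), then $\|\rho(z)\|\le r^{18}+2r^7$ by (i). Hence $\rho(z)\in\mathcal Y$, and (ii) follows.
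\end{proof}

The absence of a barrier is used only in the following lemma.

\begin{lemma}\label{complete}
If $H$ has no barrier, then $\|z\|\le r^{18}$ for every $z\in\Z^{V_0}$ with $|z|\le s$ whose coordinate sum is divisible by $4$.
\end{lemma}

\begin{proof}
After subtracting at most $s$ signed blocks, $z$ is a sum of at most $s$ differences $x-y$ with $x,y\in V_0$. So it suffices to show that $\|x-y\|\le r^{16}$. Suppose that this fails for some $x,y$.

Draw $e\in H_0$ from the equal mixture of three uniform distributions: on all of $H_0$, on its blocks through $x$, and on its blocks through $y$. Consider the random walk on $\Z^B$ that stays still with probability $1/2$, and otherwise moves by $\pm\rho(e)$ with a random sign. Its step has Fourier transform $\varphi(\omega)=\Exp\cos^2(\pi\omega\cdot\rho(e))$, for $\omega\in(\R/\Z)^B$. Put $t=r^{10}$.

After $t$ steps the walk lies in a symmetric set of size $(8t+1)^{|B|}$. So by symmetry and Cauchy--Schwarz, it is at zero after $2t$ steps with probability at least $e^{-r^3}$. It cannot then be at $\rho(x-y)$, as this would give $\|x-y\|\le4r^5+2t(8r^5+1)\le r^{16}$. Hence
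\[
\int\varphi^{2t}\ge e^{-r^3}\qquad\text{and}\qquad\int\varphi(\omega)^{2t}\cos\big(2\pi\omega\cdot\rho(x-y)\big)\,d\omega=0.
\]
At least a third of the first integral must come from those $\omega$ for which the cosine is at most $1/2$. So some such $\omega$ has $\varphi(\omega)^{2t}\ge e^{-r^3}/3$, and therefore $1-\varphi(\omega)\le r^{-7}$.

Define $\theta(v)=\omega\cdot\rho(v)$ on $V_0$, and $\theta=0$ elsewhere. Then $\dist{\theta(x)-\theta(y)}\ge1/6$. Under each of the three distributions we have $\Exp\dist{\theta(e)}^2\le r^{-7}$, and so $\dist{\theta(e)}\le(\log n)^{-2}$ with probability at least $1-r^{-3}$. Together with \eqref{good}, this gives (B1).

If (B2) fails for some arc, then at most $0.1n<0.31D$ blocks through $x$ have another point mapped outside the arc. So some block $e$ through $x$ has $\dist{\theta(e)}\le(\log n)^{-2}$ and its other three points mapped into the arc. The same holds for $y$. This gives $\dist{\theta(x)-\theta(y)}\le3/100+o(1)$, a contradiction. Thus $\theta$ is a barrier, contrary to our assumption.
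\end{proof}

\section{The key lemmas}\label{sec:key}

\begin{defin}
A \emph{network} consists of vertices, each labelled by a point of $V_0$, and a multiset of edges of size $1$ or $4$. The labels on each edge of size $4$ must form a block of $H_0$. An edge of size $1$ is called a \emph{root}, and it takes the label of its vertex. Every edge $f$ has a \emph{list} $L(f)\subseteq[m]$ and a \emph{base colour} in $L(f)$.
\begin{enumerate}[(i)]
\item A colouring of the edges from their lists is \emph{balanced} if every vertex lies in as many edges of each colour as it does in the base colouring.
\item The network is \emph{simple} if the base colouring is proper and no vertex lies in two roots.
\item The network is \emph{small} if it has no isolated vertices, all degrees and list sizes are at most $r^{O(1)}$, and each colour lies in at most $r^{O(1)}n^{1-\gamma/2}$ lists.
\end{enumerate}
\end{defin}

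For a colour $c\ge2$ write $c^-=\lfloor c/2\rfloor$. The \emph{tree pairs} $\{c,c^-\}$ form a binary tree on $[m]$.

\begin{setup}\label{roots}
We are given a family $\mathcal R$ of roots, each with a label in $V_0$, a list of size at most $100$, and a base colour. Each point labels $O(pn)$ roots, and each colour lies in $O(pn)$ of their lists. Some of the roots are \emph{spare}: there are sets $W_c\subseteq V_0$ for $c\ge2$, and for each $x\in W_c$ there is one spare root with label $x$, list $\{c,c^-\}$ and base colour $c$. To \emph{switch} this root is to give it the colour $c^-$.
\end{setup}

\subsection{Routing}

\begin{lemma}\label{routing}
Under Setup~\ref{roots} there is a small network, whose family of roots is $\mathcal R$, with the following property. For any colouring of the non-spare roots from their lists, there are vectors $z_c\in\Z^{V_0}$ with $|z_c|\le s$, for $c\ge2$, such that:
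\begin{enumerate}[(i)]
\item Suppose that for each $c$ we have $Z_c\subseteq W_c$ with $|Z_c|\le27s$ and $\|z_c-Z_c\|\le r^{18}$. Switch exactly the spare roots given by the sets $Z_c$. Then the resulting colouring of $\mathcal R$ extends to a balanced colouring.
\item Suppose that each colour appears on as many non-spare roots, modulo $4$, as in the base colouring. Then every $z_c$ has coordinate sum divisible by $4$.
\end{enumerate}
\end{lemma}

\begin{proof}
We identify colours with unit vectors of $\Z^m$. The \emph{excess} of a vertex with label $x$ is $x\otimes d\in\Z^{V_0}\otimes\Z^m$, where $d$ is its vector of colour counts minus that in the base colouring. Our aim is to make every excess zero.

\medskip\noindent\textbf{Step 1: Components.}
A \emph{variable} for the pair $\{c,c'\}$ consists of $2Q$ parallel edges of size $4$ with list $\{c,c'\}$, half of which have base colour $c$. By recolouring them we can add $\xi x\otimes(c-c')$ to the excess of each of its vertices, where $x$ is the label of that vertex and $\xi\in[-Q,Q]$ is any integer.

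A \emph{hub} is a set of vertices with distinct labels, among which are all the points of $B$. Its excess is the sum of the excesses of its vertices. To \emph{link} two hubs for $\{c,c'\}$, we do the following for each $b\in B$. Add three new vertices, labelled by the other points of a block of $H_0$ through $b$. Then add two variables, each on these three vertices and the vertex labelled $b$ in one of the hubs. By giving the two variables opposite values we keep the new vertices at excess zero. So a link can move an excess $\rho(z)\otimes(c-c')$ from one hub to the other whenever $|z|\le r^2$.

\medskip\noindent\textbf{Step 2: Active pairs.}
The \emph{successor} of a non-tree pair $\{a,b\}$ with $a>b$ is $\{a^-,b\}$. A pair is \emph{initial} if it consists of the base colour of a root and another colour in its list. A pair is \emph{active} if it is a tree pair, or is obtained from an initial pair by taking successors zero or more times. We claim that each colour $x$ lies in $O(rn^{1-\gamma/2})$ active pairs.

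Each colour lies in $O(pn)$ initial pairs. Each initial pair has at most $r$ iterated successors, and these consist of ancestors of its colours. As $x$ has at most $2m/x$ descendants, it lies in $O(rpn^2/x)$ active non-tree pairs. On the other hand, suppose that $\{x,y\}$ is active with $y>2x+1$. We always halve the larger colour, so $x$ was not obtained by halving, and this pair comes from an initial pair containing $x$. Thus $x$ also lies in at most $2x+O(rpn)$ active pairs. The smaller of the two bounds proves the claim.

\medskip\noindent\textbf{Step 3: The network.}
Each root, say with label $w$ and base colour $c_0$, has its own hub, and is attached to the vertex labelled $w$. For every other colour $c$ in its list, this hub has a variable for $\{c,c_0\}$ on each block of a cheapest expression for $w-\rho(w)$. The hub is also declared to be an \emph{input} of $\{c,c_0\}$.

Each active pair has a \emph{channel}. This is a sequence of hubs, one for each input of the pair, followed by a final hub. Each of these hubs has a variable for the pair on every block of $E$. Consecutive hubs are linked for the pair, and so are each input and its hub. The final hub of a non-tree pair $\{a,b\}$ with $a>b$ is an input of both $\{a^-,b\}$ and $\{a,a^-\}$. In the channel of a tree pair, we place the inputs from spare roots last. Every hub has just the vertices needed for its root, variables and links.

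Any input of a pair containing the colour $x$ comes either from a root with $x$ in its list, or from an active pair containing $x$ or a child of $x$. So $O(rn^{1-\gamma/2})$ hubs involve $x$. Each hub has a bounded number of links, so the network is small.

\medskip\noindent\textbf{Step 4: The colouring.}
If a root with label $w$ changes from $c_0$ to $c$, then its hub has excess $w\otimes(c-c_0)$. We use its variables to turn this into $\rho(w)\otimes(c-c_0)$, and send that to the channel of $\{c,c_0\}$.

We treat the non-tree channels in decreasing order of the sum of their colours, and then the tree channels. In the channel of $\{a,b\}$, the $i$th input delivers $\rho(v_i)\otimes(a-b)$ for some $v_i$ with $|v_i|\le s$. Put $u_0=0$, and obtain $u_i$ by applying Lemma~\ref{compress} to $u_{i-1}+v_i$. The $i$th hub receives $\rho(u_{i-1}+v_i)\otimes(a-b)$ in total, and passes on $\rho(u_i)\otimes(a-b)$. It cancels the difference with its variables, using Lemma~\ref{basis}(ii). The final hub of a non-tree channel splits what it receives according to $a-b=(a-a^-)+(a^--b)$, and sends the two parts on.

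In the channel of $\{c,c^-\}$, let $z_c$ be the last vector $u_i$ before the spare roots. Beyond this point we add the inputs without compressing them, so the vectors have norm at most $28s\le r^2$. The final hub receives $\rho(z_c-Z_c)\otimes(c-c^-)$, which it can cancel by Lemma~\ref{basis}(ii). This proves (i).

For (ii), switch no spare roots and stop before the final cancellations. The total excess is then $\sum_c\rho(z_c)\otimes(c-c^-)$. Map $\Z^{V_0}$ to $\Z/4\Z$ by taking the coordinate sum. Blocks map to zero, so recolouring an edge of size $4$ does not change the image of the total excess. By assumption, the roots contribute zero to this image. The vectors $c-c^-$ are linearly independent modulo $4$, so each $\rho(z_c)$ maps to zero. So does $z_c$, by Lemma~\ref{basis}(i).
\end{proof}

\subsection{Making the network simple}

\begin{lemma}\label{simple}
The network in Lemma~\ref{routing} may be taken to be simple.
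\end{lemma}

\begin{proof}
Consider a vertex with label $x$, lying in edges $f_1,\dots,f_d$ with base colours $b_1,\dots,b_d$. Choose a set $P$ of $N$ colours containing all their lists, where $N=r^{O(1)}$ is the same for every vertex and $N\ge3d$. The network has at most $r^{O(1)}n^{2-\gamma/2}$ vertices. So by always adding the least used colours, we can ensure that each colour lies in at most $r^{O(1)}n^{1-\gamma/2}$ of the sets $P$.

Replace the vertex by vertices $\alpha_1,\dots,\alpha_N$ labelled $x$, and triples $\beta_1,\dots,\beta_N$ labelled by the other points of a block of $H_0$ through $x$. Attach $f_i$ at $\alpha_i$. Add an edge $\{\alpha_i\}\cup\beta_j$ with list $P$ for all $i,j$, except when $i=j\le d$. The new edges form a bipartite graph between the $\alpha_i$ and the $\beta_j$.

We claim that for any rearrangement $a_1,\dots,a_d$ of $b_1,\dots,b_d$, this graph has a proper colouring from $P$ in which $\alpha_i$ misses $a_i$ and $\beta_i$ misses $b_i$ for all $i\le d$. First treat the colours that occur among the $b_i$, one at a time. A colour occurring $j$ times requires a perfect matching between two sets of size $N-j$. The unused edges between these sets have minimum degree at least $N-j-d\ge(N-j)/2$, so the matching exists by Hall's theorem. The remaining graph is regular, and K\H onig's theorem provides the other colours.

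We use the case $a_i=b_i$ as the base colouring. After doing this at every vertex we have a small simple network. By the claim, every balanced colouring of the old network extends to a balanced colouring of the new one.
\end{proof}

\subsection{Embedding}

\begin{lemma}\label{embed}
Consider a small simple network whose roots are as in Setup~\ref{roots}. Suppose that some slots and blocks are \emph{reserved}, with $O(pn)$ reserved slots at each point and in each colour, and $O(pn)$ reserved blocks through each point. Then there are a set $\mathcal N$ of unreserved slots and a set $\mathcal A$ of unreserved blocks with the following properties.
\begin{enumerate}[(i)]
\item Each point and each colour is in at most $\sigma n$ slots of $\mathcal N$, and $\mathcal A$ has maximum degree at most $\sigma n$.
\item Each root $u$ has its own \emph{root block} $e_u\in\mathcal A$, which contains its label $x_u$. Every point lies in $O(pn)$ root blocks. The triples $e_u\sm\{x_u\}$ of roots with the same base colour are disjoint.
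\item Any balanced colouring gives a colouring of $\mathcal A$ in which each $e_u$ has the colour of $u$. If we ignore the point $x_u$ of each $e_u$, this covers every slot of $\mathcal N$ exactly once, and no other slot.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P(\alpha)$ be the set of base colours at the vertex $\alpha$. We choose the following objects greedily, in this order. The slots that they take form $\mathcal N$.
\begin{enumerate}[(a)]
\item For each vertex $\alpha$, a triple $\tau_\alpha$ that forms a block with the label of $\alpha$. It takes the slots $\tau_\alpha\times P(\alpha)$. If $\alpha$ lies in a root $u$, then this block is $e_u$ and we put it in $\mathcal A$.
\item For each edge $f$ of size $4$, twelve outer blocks that extend the labels and triples of its vertices to a sound flower, with crown $T_f$. We put the outer blocks in $\mathcal A$ and take the slots $T_f\times L(f)$.
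\item For each such $f$, with base colour $c_0$, and each $c\in L(f)\sm\{c_0\}$, matchings $M^\pm_{f,c}$ as in the definition of absorbability for $T_f$. We put their blocks in $\mathcal A$ and take the slots $V(M^-_{f,c})\times\{c_0,c\}$.
\end{enumerate}

We check that no slot or block of $\mathcal A$ need be used twice. As the network is small, we take at most $r^{O(1)}n^{1-\gamma/2}$ slots in each colour. Call a point \emph{full} once $\sigma n/4$ slots have been taken at it; there are always $o(\sigma n)$ full points. At each step, let $U$ consist of the full points and the points with a reserved or taken slot in one of the colours involved. Then $|U|\le\sigma n$, and we choose all new points outside $U$.

Each step takes $r^{O(1)}$ slots at any point. The number of blocks of $\mathcal A$ through a point is at most the number of slots taken there, plus the number of roots that it labels. So (i) holds, and at every step the set $\mathcal U$ of reserved or used blocks has maximum degree at most $\sigma n$.

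In (a) we maintain the following condition for every edge $f$ of size $4$. If $j$ of its triples have been chosen, then a random flower with this centre and these petals is unsound with probability at most $\eta^{2^{1-j}}$. This holds for $j=0$, as the labels of $f$ form a good block. By Markov's inequality, a random petal for $\alpha$ violates the condition for a given $f$ with probability at most $\eta^{1/8}$, and $\alpha$ lies in only $r^{O(1)}$ edges. If $\alpha$ lies in a root, we also avoid $\mathcal U$ and the points that already lie in $Kpn$ root triples. For a large constant $K$ there are at most $n/100$ such points. So a random petal is suitable with probability at least $9/10$. The triples of roots with the same base colour take slots in that colour, so they are disjoint, and (ii) holds.

In (b), random outer tuples give a sound flower with probability at least $1-\eta^{1/8}$. They avoid $\mathcal U$, and their crown avoids $U$, with probability $1-O(\sigma)$. Step (c) is possible because $T_f$ is absorbable: use the obstacle $(U\sm T_f,\mathcal U)$.

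Now consider a balanced colouring, and an edge $f$ of size $4$ with colour $c^*$. Give its outer blocks the colour $c^*$. For each $c\in L(f)\sm\{c_0\}$, give $M^+_{f,c}$ the colour $c$ and $M^-_{f,c}$ the colour $c_0$, except that we exchange these two colours if $c=c^*$. This covers each slot taken for $f$ exactly once. The only other slots that it covers are $\tau_\alpha\times\{c^*\}$ for $\alpha\in f$. Each $\alpha$ lies in exactly one edge of each colour in $P(\alpha)$, so (iii) follows.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proof}

\subsection{An approximate colouring}
Put $\beta=1/3000$.

\begin{lemma}\label{approx}
Suppose that some blocks and slots are called \emph{ordinary}, and that each point is in equally many ordinary blocks and ordinary slots. Suppose that each point and each colour is in at most $2\sigma n$ non-ordinary slots. Then we can properly colour some of the ordinary blocks, covering only ordinary slots, so that at most $n^{1-\beta}$ ordinary blocks through each point are uncoloured, and at most $n^{1-\beta}$ ordinary slots in each colour are uncovered.
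\end{lemma}

\begin{proof}
Call $(e,c)$ \emph{available} if the block $e$ and the slots $e\times\{c\}$ are ordinary. Each ordinary block or slot is involved in $O(\sigma n)$ unavailable pairs.

A \emph{demand} assigns reals $\psi(e)$ to the blocks and $\phi(x,c)$ to the slots, so that $\sum_{e\ni x}\psi(e)=\sum_c\phi(x,c)$ for every $x$. A weighting $\xi$ of the pairs $(e,c)$ \emph{supplies} the demand given by $\psi(e)=\sum_c\xi(e,c)$ and $\phi(x,c)=\sum_{e\ni x}\xi(e,c)$.

Any demand bounded by $M$ is supplied by weights of size $O(M/n)$. Indeed, let $J$ be the all-ones matrix. The matrix $(D-1)I+J$ has an inverse of $\ell_\infty$ operator norm at most $2/(D-1)$. Let $\alpha_c\in\R^V$ solve
\[
\big((D-1)I+J\big)\alpha_c=\phi(\cdot,c)-\frac1m\sum_{c'}\phi(\cdot,c').
\]
Then $\sum_c\alpha_c=0$, and as $H$ is a Steiner system, $\xi(e,c)=\psi(e)/m+\sum_{x\in e}\alpha_c(x)$ supplies the demand.

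Suppose that the demand is supported on ordinary blocks and slots, and restrict $\xi$ to the available pairs. The demand that remains unsupplied is again supported there, and is bounded by $O(\sigma M)$. Start with weight $1/m$ on every available pair, and with the target of $1$ on every ordinary block and slot. Iterating the correction gives weights $w(e,c)=(1+O(\sigma))/m$ on the available pairs that meet this target exactly.

Form a $5$-uniform hypergraph on the ordinary blocks and slots by including the edge $\{e\}\cup(e\times\{c\})$ with probability $w(e,c)D/2$, independently. Its codegrees are at most $1$. By the Chernoff bound, we may assume that all its degrees are $D/2\pm n^{2/3}$. Apply Theorem~\ref{EGJ} with $\Delta=D/2+n^{2/3}$. As the sets $S$, take the edges whose block contains a given point, and the edges with a given colour. The resulting matching is the required colouring.
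\end{proof}

\subsection{The exact colouring}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{structure}]
If $n\equiv1\pmod{12}$, declare one slot at each point to be \emph{void}, so that $D/2$ colours have five void slots and the others have one. Otherwise there are no void slots. In both cases, each point has $D$ non-void slots, and the number of non-void slots in each colour is divisible by $4$.

\medskip\noindent\textbf{Step 1: Random reserves.}
Independently make each non-void slot \emph{flexible}, \emph{auxiliary} or \emph{spare}, with probabilities $p$, $4p$ and $p$, and otherwise leave it untyped. Independently make each block \emph{loose} with probability $p^5$. For $c\ge2$, let $W_c$ be the set of $x\in V_0$ for which $(x,c)$ is spare. The blocks through a point are otherwise disjoint, so by the Chernoff bound and \eqref{good} we may assume the following.
\begin{enumerate}[(R1)]
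\item Each point $v$ has $h_v=(1\pm0.1)pD$ flexible slots and at least $3pD$ auxiliary slots, and lies in $\lambda_v\le p^5n$ loose blocks. Each point and each colour is in at most $7pn$ typed slots.
\item For each block, at least $p^4n/4$ colours are flexible at all four of its points.
\item For each slot $(v,c)$, at least $p^8n/4$ loose blocks through $v$ have their other three points flexible in colour $c$.
\item For each $c\ge2$, every $x\in V_0$ lies in at least $p^3n/4$ blocks of $H_0$ whose other three points are in $W_c$. Every point lies in at most $2p^2n$ blocks that contain two other points of $W_c$.
\end{enumerate}

\medskip\noindent\textbf{Step 2: Mobile blocks and roots.}
For each point $v$, take the graph from Lemma~\ref{template} with $h=h_v$, and delete $h_v-\lambda_v$ vertices of $Z$. Identify $h_v$ of the remaining vertices of $Z$ with the flexible slots at $v$. Identify the other $\lambda_v$, and the vertices of $Y$, with distinct auxiliary slots at $v$. We call these $3h_v+\lambda_v$ slots the \emph{template slots} at $v$. After deleting any $\lambda_v$ flexible slots, the graph has a perfect matching.

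For each vertex of $X$ we choose a \emph{mobile} block $g$ through $v$, and let $L(g)$ be the set of colours of the slots adjacent to this vertex. The other three points of $g$ are its \emph{guests}. For each guest $x$ we reserve the \emph{guest slots} $\{x\}\times L(g)$.

We choose the mobile blocks greedily, so that they are distinct and not loose, their guests lie in $V_0$, and the guest slots are distinct, untyped and non-void. We also ensure that no point is a guest more than $Kpn$ times, where $K$ is a large constant. This is possible because each colour lies in $O(pn)$ lists $L(g)$, so these conditions exclude at most $n/100+o(n)$ of the $D$ blocks through $v$.

For each mobile block $g$ and each of its guests $x$, create $|L(g)|-1$ roots with label $x$, list $L(g)$ and arbitrary base colours. Also create the spare roots for the sets $W_c$. Then Setup~\ref{roots} holds, and Lemmas~\ref{routing} and~\ref{simple} give a network. Apply Lemma~\ref{embed}, reserving the loose and mobile blocks, the void, template and guest slots, and the slots $(x,c)$ with $x\in W_c$. We obtain $\mathcal N$ and $\mathcal A$. Call all remaining blocks and slots ordinary.

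Each point $v$ is in equally many ordinary blocks and ordinary slots, by the following three counts.
\begin{itemize}
\item The template slots at $v$ are as many as its own mobile blocks and its loose blocks together.
\item Its guest slots and reserved spare slots are as many as the mobile blocks in which it is a guest and the roots that it labels together.
\item Its slots in $\mathcal N$ are as many as the other blocks of $\mathcal A$ through it, by Lemma~\ref{embed}(iii).
\end{itemize}

\medskip\noindent\textbf{Step 3: Covering the ordinary slots.}
Apply Lemma~\ref{approx}. At most $n^{1-\beta}$ ordinary slots remain uncovered at each point and in each colour. For each such slot $(v,c)$ in turn, give the colour $c$ to an uncoloured loose block through $v$ whose other three slots in this colour are flexible and uncovered. We avoid points that have already served $n^{1-\beta/2}$ times as one of these other three. This excludes $O(n^{1-\beta/2})=o(p^8n)$ of the blocks given by (R3), so a choice is always available.

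Next give each remaining ordinary or loose block a colour that is flexible and uncovered at all four of its points. At most $\lambda_v+n^{1-\beta}\le2p^5n$ flexible slots are ever covered at a point $v$, so (R2) allows this. Now all ordinary slots are covered. By the count in Step 2, exactly $\lambda_v$ flexible slots are covered at each $v$.

Colour the mobile blocks according to perfect matchings in the templates. For each guest of a mobile block $g$, give its $|L(g)|-1$ roots the remaining colours of $L(g)$, one each. For now, give the spare roots their base colours. Regard a root with label $x$ and colour $c$ as covering $(x,c)$. Then every non-void slot outside $\mathcal N$ is covered exactly once.

Let $z_c$ be the vectors given by Lemma~\ref{routing}. Suppose that we have sets $Z_c$ as in part (i) of that lemma. Then Lemma~\ref{embed}(iii) completes the colouring of $H$, and it becomes proper when we uncolour the root blocks of the switched roots.

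\medskip\noindent\textbf{Step 4: The case of no barrier.}
Let $\nu_c$ be the number of slots of $\mathcal N$ in colour $c$. Counting the other non-void slots in this colour shows that the number of roots coloured $c$ is $-\nu_c$ modulo $4$. By Lemma~\ref{embed}(iii), the number of roots with base colour $c$ is also $-\nu_c$ modulo $4$. So by Lemma~\ref{routing}(ii), every $z_c$ has coordinate sum divisible by $4$.

If $H$ has no barrier, then Lemma~\ref{complete} allows us to take $Z_c=\emptyset$ for all $c$. We obtain a proper colouring with $m$ colours, which proves Theorem~\ref{structure}.

\medskip\noindent\textbf{Step 5: The general case.}
We choose the sets $Z_c$ randomly and independently. Write $z_c$ as a sum of at most $s$ terms $\pm x$. To \emph{expand} such a term is to replace it by the three terms $\mp(e-x)$, where $e$ is a block of $H_0$ through $x$. This changes the vector by one of cost $1$.

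Using independent uniformly random blocks, expand each positive term once. Expand each negative term, and then expand each of the three resulting terms. We obtain at most $9s$ negative terms, each of which involves any given point with probability $O(1/n)$. Now expand each of these, using a uniformly random block whose other three points lie in $W_c$.

The result is a sum of at most $27s$ points of $W_c$. By (R4), any given point occurs in it with probability at most
\[
9s\cdot O(1/n)\cdot6p^2n\cdot\frac4{p^3n}=O\Big(\frac s{pn}\Big),
\]
and some point occurs twice with probability $O(s^2/(p^3n))=o(1)$. Condition on there being no repetition, and let $Z_c$ be the resulting set. Then $\|z_c-Z_c\|\le13s$, so these sets are suitable.

Any point lies in $O(pn)$ root blocks, so in expectation it lies in $O(s)$ blocks of switched roots. By Lemma~\ref{embed}(ii), each $c$ contributes at most two of these. By the Chernoff bound, for some outcome the blocks of switched roots have maximum degree $O(\log n)$. We uncolour them, and then colour them greedily with $O(\log n)$ new colours. This proves Theorem~\ref{main}.
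\end{proof}

\section{Concluding Remarks}

\subsection{Systems with a barrier}
The converse of Theorem~\ref{structure} is false. The lines of the affine space $\mathbb F_4^d$ form a resolvable $S(2,4,4^d)$, and any non-trivial additive character is a barrier, since the points of each line sum to zero. For systems with a barrier we prove only Theorem~\ref{main}, and we have not tried to optimise its implied constant. It would be interesting to characterise those that are resolvable.

\subsection{Larger blocks}
A pass exchanges two points of a block for the other two, and so preserves the size of the register. With blocks of size $k\ge5$ the register would grow at every step. Our argument therefore says nothing about $S(2,k,n)$ for $k\ge5$, and we do not know whether almost all such systems with $k\mid n$ are resolvable.

\end{document}
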